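\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\Sc}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Hausdorff dimension of self-affine sponges]{Diophantine dependence and failure of variational principles for the Hausdorff dimension of self-affine sponges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hausdorff dimension of a self-affine set is not determined by its linear parts and exact overlaps, even under strong separation and exponential separation in all principal projections. We construct families $(K_\tau)_{\tau\in\R}$ of self-affine sponges in $\R^5$, with rational data apart from one translation parameter $\tau$, whose dimension drops by a definite amount once the irrationality exponent of $\tau$ exceeds $2+\varepsilon$. In particular, the Hausdorff dimension of self-affine sets is not lower semicontinuous, and is not a pointwise limit of continuous functions of the maps. We also show that the variational principles known for Sierpinski, Gatzouras--Lalley and Bara\'nski sponges do not extend to general sponges. There is a strongly separated sponge in $\R^5$ whose dimension exceeds the supremum of the dimensions of all invariant, inhomogeneous Bernoulli, inhomogeneous Markov and inhomogeneous Mandelbrot measures. Both results persist under fractal percolation, and hold in $\R^4$ if strong separation is dropped.
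\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Hausdorff dimension of self-affine sponges, the attractors of affine iterated function systems (IFS) with diagonal linear parts, and of the statistically self-affine sets obtained from them by percolation. Two principles have guided the theory. The first is that the dimension of the set is the supremum of the dimensions of measures with a multiplicative structure. The second is that, for given linear parts, the translations affect the dimension only through exact overlaps. Our goal is to show that both principles fail in general.

We begin with the evidence in their favour. The first goes back to the carpets of Bedford and McMullen \cite{Bed,McM} and to the Sierpinski sponges of Kenyon and Peres \cite{KP}, which carry a Bernoulli measure of full dimension. So do Gatzouras--Lalley and Bara\'nski carpets \cite{LG,Bar}. Feng and Hu \cite{FH} found an ergodic measure of full dimension whenever all the maps have the same diagonal linear part, whatever the overlaps. Das and Simmons \cite{DS} then discovered sponges in $\R^3$ for which invariant measures do not suffice. They obtained larger dimensions with Bernoulli measures whose weights oscillate in logarithmic time, and proposed these measures as a substitute.

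On the random side, Gatzouras and Lalley \cite{GL} computed the dimension of fractal percolation on Sierpinski carpets. Barral and Feng \cite{BF} treated Sierpinski sponges in every dimension, through a variational principle over Mandelbrot measures. The most general principle of this kind is due to Barral and Brunet \cite{BB}. For percolation on a \emph{good} sponge, in which the relevant principal projections of two pieces either coincide or have disjoint interiors, the Hausdorff dimension is the supremum of the dimensions of inhomogeneous Mandelbrot measures. This statement makes sense for every self-affine set, and one would like to know whether it always holds.

The second principle is a form of the exact overlaps conjecture. On the line it was proved under exponential separation by Hochman \cite{Hoc}, and recently in general by OpenAI \cite{OAI} and by Kittle and Kogler \cite{KK}. For irreducible self-affine systems we refer to \cite{BHR,HR,LPZ}, and for diagonal systems without exact overlaps in any coordinate to Rapaport \cite{Rap}. Closest to our setting, Fraser and Shmerkin \cite{FS} and Pardo-Sim\'on \cite{PS} translate the columns of a carpet and find the same Hausdorff dimension for all exponentially separated translations. In transversal one-parameter families of self-similar measures, the exceptional parameters are countable \cite{Wu}. Moreover, the dimension of the image of a fixed ergodic measure is a lower semicontinuous function of the translations \cite{Fen}. There are systems with extremely close cylinders and no exact overlaps \cite{Bak,BK}, but on the line this does not affect the dimension, by \cite{OAI,KK}. (Box dimensions behave less well; see \cite{Jur,Box}.)

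We will prove that the Hausdorff dimension of strongly separated sponges detects the irrationality exponent of a translation parameter, to any prescribed accuracy (Theorem~\ref{A}). A drop in dimension thus occurs under exponential separation, without any new exact overlap, and on a set of parameters of dimension close to $1$. We will then construct a sponge on which a measure of nearly full dimension must correlate its first $t$ symbols with the following ones, by an amount of information proportional to $t$, for every large $t$ (Theorem~\ref{B}). This excludes at once all the classes of measures mentioned above.

Both results come from one construction (Theorem~\ref{C}). Its first ingredient is the oscillation in logarithmic time discovered in \cite{DS}, which we make rigid. Using three coordinates, we build a sponge on which every measure of nearly full dimension has to run through the maps in a prescribed cyclic order, with stages of prescribed macroscopic lengths. The second ingredient is a further coordinate, with digits $x+\tau y$. In some stages it receives more entropy than it can display, and in others too little. It has full dimension only if multiplication by $\tau$ carries the surplus over to the later stages. When $\tau$ is well approximable, this transport sometimes fails. For a suitable lacunary $\tau$, it succeeds only if the later digits are chosen in view of the earlier ones.

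Precise statements are given in the next section.

\section{Main results}\label{main}

\subsection{Self-affine and statistically self-affine sponges}
A \emph{diagonal IFS} in $\R^d$ is a finite family $\Phi=(f_\iota)_{\iota\in\I}$ of affine maps whose linear parts $A_\iota$ are diagonal, with diagonal entries in $(0,1)$. Put $\Sigma=\I^{\N}$, where $\N=\{1,2,\dots\}$, and $\pi(\sigma)=\lim_t f_{\sigma_1}\circ\cdots\circ f_{\sigma_t}(0)$. The attractor $K=\pi(\Sigma)$ is a self-affine sponge. The system is \emph{strongly separated} if the sets $f_\iota(K)$ are pairwise disjoint. A \emph{rational family} $(\Phi_\tau)_{\tau\in\R}$ is a family of diagonal IFS of the form
$$
f_{\iota,\tau}(x)=A_\iota x+v_\iota+\tau v'_\iota ,
$$
where $A_\iota$, $v_\iota$ and $v'_\iota$ have rational entries. We then write $\pi_\tau$ and $K_\tau$.

Given $\rho\in(0,1]$, keep each non-empty finite word independently with probability $\rho$. The image under $\pi$ of the set of sequences all of whose prefixes are kept is a statistically self-affine sponge, denoted by $K(\rho)$. It is contained in $K=K(1)$, and it is non-empty with positive probability if $\rho\,\#\I>1$. This inequality will hold for all the systems below.

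\subsection{The Hausdorff dimension and the irrationality exponent}
The irrationality exponent $\mu(\tau)\in[2,\infty]$ of an irrational number $\tau$ is the supremum of those $\mu$ for which $|\tau-a/q|\le q^{-\mu}$ has infinitely many rational solutions.

\begin{thm}[Diophantine dependence]\label{A}
Let $2\le\mu_0<\mu_1<\infty$ and $\rho\in(0,1]$. There exist an integer $d$, a rational family $(\Phi_\tau)_{\tau\in\R}$ of strongly separated IFS in $\R^d$, and numbers $D<D'$ with the following properties.
\begin{enumerate}
\item If $\tau$ is irrational and $\mu(\tau)\le\mu_0$, then $\dim_HK_\tau\ge\dim_HK_\tau(\rho)\ge D'$ almost surely on $\{K_\tau(\rho)\ne\emptyset\}$.
\item If $\tau$ is rational or $\mu(\tau)>\mu_1$, then $\dim_HK_\tau(\rho)\le\dim_HK_\tau\le D$.
\end{enumerate}
If $\mu_0=2$, one can take $d=5$.
\end{thm}

In a rational family, the coefficients of a composition of $t$ maps have the form $(a+\tau a')/N^t$, with a fixed integer $N$ and integers $|a|,|a'|\le C^t$. Hence the exact overlaps, in $\R^d$ and in every principal projection, are the same for all irrational $\tau$. For transcendental $\tau$ the coefficients even satisfy the same polynomial relations over $\mathbb Q$. If $\mu(\tau)<\infty$, then in every principal projection two such compositions either coincide or are at distance at least $c^t$, for some $c>0$. This is the sense in which we speak of exponential separation.

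Recall that $\mu(\tau)=2$ for almost every $\tau$ and, by Roth's theorem, for every algebraic irrational $\tau$. By Jarn\'\i k's theorem, $\dim_H\{\tau:\mu(\tau)\ge\mu\}=2/\mu$ (see \cite{Bug} for these facts). The case $\mu_0=2$ therefore gives the following.

\begin{cor}\label{corA}
For every $\varepsilon>0$ there are a rational family of strongly separated IFS in $\R^5$ and numbers $D<D'$ such that:
\begin{enumerate}
\item $\dim_HK_\tau\ge D'$ for almost every $\tau$, and for every algebraic irrational $\tau$;
\item $\dim_HK_\tau\le D$ on a set of Hausdorff dimension larger than $1-\varepsilon$, made of transcendental numbers with $\mu(\tau)<\infty$;
\item the function $\tau\mapsto\dim_HK_\tau$ fails to be lower semicontinuous at almost every point. It has no point of continuity, so it is not a pointwise limit of continuous functions.
\end{enumerate}
\end{cor}

Conversely, assertion (1) for the families obtained as $\mu_1\downarrow2$ implies Roth's theorem, by Theorem~\ref{A}(2). So evaluating the dimension of sponges with algebraic coefficients requires Diophantine information of that strength.

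\subsection{Failure of the variational principles}
Let $m$ be a Borel probability measure on $\Sigma$. For $t,M\in\N$, let $I_m(t,M)$ be the mutual information under $m$ between $(\sigma_1,\dots,\sigma_t)$ and $(\sigma_{t+1},\dots,\sigma_{Mt})$.

\begin{de}
The measure $m$ has \emph{short memory} if $\liminf_{t\to\infty}I_m(t,M)/t=0$ for every $M$.
\end{de}

Shift-invariant measures have short memory, because their block entropies are asymptotically linear. So do Markov measures of finite order with time-dependent transitions, and measures satisfying $m[vv']\le Cm[v]m[v']$ on cylinders; for these $I_m$ is bounded. So does every product $\bigotimes_k\nu_k$, where $0=t_0<t_1<\cdots$ are arbitrary integers and $\nu_k$ is an arbitrary probability vector on $\I^{t_{k+1}-t_k}$.

For such a sequence $(t_k)$, attach to each word $v$ of length $t_k$ a non-negative random vector $W(v)$, indexed by $\I^{t_{k+1}-t_k}$, with expectation $\nu_k$. Assume that these vectors are independent and that their law depends only on $k$. They may be coupled with the percolation. We call the limit of the associated multiplicative cascade on $\Sigma$ an \emph{inhomogeneous Mandelbrot measure}. This class contains the measures used in \cite{BF,BB}.

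\begin{thm}[Full dimension requires long memory]\label{B}
Let $\rho\in(0,1]$. There exist a strongly separated diagonal IFS in $\R^5$ and numbers $D<D'$ such that:
\begin{enumerate}
\item $\dim_HK\ge\dim_HK(\rho)\ge D'$ almost surely on $\{K(\rho)\ne\emptyset\}$;
\item if $m$ has short memory, then $\pi m$ is carried by a set of Hausdorff dimension at most $D$;
\item the image under $\pi$ of any inhomogeneous Mandelbrot measure is almost surely carried by a set of Hausdorff dimension at most $D$.
\end{enumerate}
The system is the member $\tau=\sum_{k\ge0}9^{-96\cdot16^k}$ of a rational family.
\end{thm}

\subsection{Sponges which impose a schedule}
Fix integers $b\ge2$ and $r\ge1$, and a real number $\Lambda>1$. A \emph{digit} is a pair $a=(x,y)$ with $x,y\in\{0,\dots,b-1\}^r$. For a finite or infinite sequence $\mathbf a=(a_p)_{p\ge1}$ of digits, put
$$
\xi_\tau(\mathbf a)=\sum_p(x_p+\tau y_p)\,b^{-p}\in\R^r .
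$$
A \emph{schedule} assigns to each real $p>0$ a non-empty set $\Sc(p)$ of digits, in such a way that $\Sc(\Lambda p)=\Sc(p)$, and $(1,\Lambda]$ is a finite union of non-degenerate intervals on which $\Sc$ is constant. It defines the Moran set
$$
E_\tau(\Sc)=\{\xi_\tau(\mathbf a):\ a_p\in\Sc(p)\text{ for all }p\in\N\}.
$$
From now on $\log$, entropy $H$ and mutual information $I$ are taken in base $b$. For a random vector $X$, let $H_R(X)$ be the entropy of the grid cube of side $b^{-R}$ which contains $X$. For a measure $\nu$, put $\underline{\dim}_H\nu=\inf\{\dim_HE:\nu(E)>0\}$.

\begin{thm}\label{C}
Let $\Sc$ be a schedule, $M\in\N$, $\delta>0$ and $\rho\in(0,1]$. There exist a rational family of strongly separated IFS in $\R^{r+4}$, an integer $L$, and numbers $D<D'$ such that the following hold for every $\tau\in\R$.
\begin{enumerate}
\item If $\dim_HE_\tau(\Sc)=r$, then $\dim_HK_\tau(\rho)\ge D'$ almost surely on $\{K_\tau(\rho)\neq\emptyset\}$.
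\item Let $m$ be a probability measure on $\Sigma$ with $\underline{\dim}_H\pi_\tau m>D$. Then for every large $t\in\N$, with $n=Lt$, there are a number $\phi>0$ and a random sequence of digits $\mathbf a=(a_p)_{p\le Mn}$ such that
\begin{align}
&a_p\in\Sc(p/\phi)\quad\text{for all }p\le Mn,\label{c1}\\
&H_{Mn}(\xi_\tau(\mathbf a))\ge(rM-\delta)n,\label{c2}\\
&I\big((a_p)_{p\le n};(a_p)_{p>n}\big)\le4I_m(t,M)+\delta n.\label{c3}
\end{align}
\end{enumerate}
\end{thm}

We prove Theorem~\ref{C} in Section~\ref{secC}, Theorem~\ref{A} in Section~\ref{secA}, and Theorem~\ref{B} in Section~\ref{secB}. The short Section~\ref{last} treats $\R^4$ and lists what remains open.

\section{Construction of the sponges. Proof of Theorem~\ref{C}}\label{secC}

We use a small parameter $\kappa>0$, chosen at the end. In this section the constants in $O(\cdot)$ depend only on $\Sc$ and $M$, unless a subscript says otherwise. The threshold in ``for large $R$'' may depend on all the data.

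\subsection{The maps}
Put
$$
\omega=\frac{2\pi}{\ln\Lambda},\qquad c=\frac{1-\ii\omega}{1+\ii\omega},\qquad\gamma=\frac1{1+\omega^2}.
$$
We can write $\Sc(p)=\widehat\Sc(p^{\ii\omega})$, where $\widehat\Sc$ is constant on each of finitely many arcs partitioning the unit circle. Choose a finite subset $\Theta$ of the circle whose intersection with each of these arcs is $\kappa$-dense in that arc. Its elements are called \emph{types}.

For $u\in\mathbb C$, write $[u]_1=\Re u$, $[u]_2=\Im u$ and $[u]_3=-\Re u-\Im u$. For $u\in\Theta$, set
\begin{gather*}
\alpha_j(u)=1-\kappa[\bar cu]_j\quad(j=1,2),\qquad\alpha_3(u)=1,\\
\beta_j(u)=\tfrac12\alpha_j(u)+\kappa[u]_j\quad(j=1,2,3).
\end{gather*}
Take a large integer $L$ with
\begin{equation}\label{L}
1+\log\#\Theta+\log(1/\rho)\le\kappa^3L.
\end{equation}
A letter $\iota\in\I$ consists of a type $u$, three integers $1\le k_j\le b^{\lfloor L\beta_j(u)\rfloor}$, and $L$ digits $a_1,\dots,a_L\in\widehat\Sc(u)$. The map $f_{\iota,\tau}$ acts on $\R^3\times\R^r\times\R$ as follows.
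\begin{itemize}
\item In coordinate $j\le3$, it maps $[0,1]$ increasingly onto an interval $J_j(u,k_j)\subset[0,1]$ of length $b^{-\lfloor L\alpha_j(u)\rfloor}$. For each $j$ we choose these intervals pairwise disjoint, with rational endpoints. This is possible because $\alpha_j-\beta_j\ge1/4$.
\item On $\R^r$, it is $x\mapsto b^{-L}x+\xi_\tau(a_1,\dots,a_L)$.
\item In the last coordinate, it maps $[0,1]$ increasingly onto a subinterval of length $b^{-L^2}$ with rational endpoints. Distinct letters receive disjoint intervals. This is possible because $\log\#\I=O(L)$.
\end{itemize}
This is a rational family, and the last coordinate ensures strong separation. Also $\rho\,\#\I>1$ by \eqref{L}. We put
$$
D'=r+\tfrac32+\gamma\kappa^2-\kappa^{5/2},\qquad D=D'-\kappa^{5/2}.
$$

\subsection{The first three coordinates}
Fix a sequence $(u_t)_{t\in\N}$ of types. For real $p>0$, put
$$
u(p)=u_{\lceil p/L\rceil},\qquad Z(p)=\int_0^pu(q)\,dq,\qquad z(p)=Z(p)/p .
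$$
For $j=1,2$, let $p_j$ be the inverse of the increasing function
$$
C_j(p)=\int_0^p\alpha_j(u(q))\,dq=p\,(1-\kappa[\bar cz(p)]_j),
$$
and let $C_3$ and $p_3$ be the identity. Define
$$
G(R)=\sum_{j=1}^3[Z(p_j(R))]_j=\sum_{j=1}^2\int_R^{p_j(R)}[u(p)]_j\,dp .
$$
Since $|z|\le1$, we have $p_j(R)=R+O(\kappa R)$ and $G(R)=O(\kappa R)$.

Let $F\subset\R^3$ be the set of the first three coordinates of the points $\pi_\tau(\sigma)$, where $\sigma$ has the given types. It is a product of three Cantor sets. If $p=Lt$, generation $t$ of the $j$-th factor consists of $b^{C_j(p)/2+\kappa[Z(p)]_j+O(t)}$ disjoint intervals, of common length $b^{-C_j(p)+O(t)}$. Taking $t=\lceil p_j(R)/L\rceil$, giving equal masses to these intervals, and using \eqref{L}, we obtain the following.

\begin{lem}\label{count}
For large $R$, uniformly in the sequence of types, $F$ is covered by $b^{3R/2+\kappa G(R)+O(\kappa^3R)}$ cubes of side $b^{-R}$, which can be chosen from the first $\lceil2R/L\rceil$ types alone. Moreover, $F$ carries a probability measure which, for large $R$, gives mass at most $b^{-3R/2-\kappa G(R)+O(\kappa^3R)}$ to every cube of side $b^{-R}$.
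\end{lem}

The next lemma is the source of rigidity. Put
$$
w(p)=u(p)-(1+\ii\omega)z(p).
$$

\begin{lem}\label{calib}
For $0<R_1<R_2$,
\begin{multline*}
\frac1\kappa\int_{R_1}^{R_2}G(R)\frac{dR}{R^2}
=\gamma\int_{R_1}^{R_2}\big(1-|w(p)|^2\big)\frac{dp}p\\
+\frac{|z(R_1)|^2-|z(R_2)|^2}2+O\Big(\kappa\Big(1+\ln\frac{R_2}{R_1}\Big)\Big).
\end{multline*}
\end{lem}

\begin{proof}
We have $G(R)=\sum_{j=1}^2\int_0^\infty[u(p)]_j(\mathbf 1_{C_j(p)<R}-\mathbf 1_{p<R})\,dp$. If $p$ and $C_j(p)$ both lie in $[R_1,R_2]$, then
$$
\int_{R_1}^{R_2}(\mathbf 1_{C_j(p)<R}-\mathbf 1_{p<R})\frac{dR}{R^2}=\frac1{C_j(p)}-\frac1p=\frac{\kappa[\bar cz(p)]_j+O(\kappa^2)}p .
$$
For the other values of $p$ this integral is $O(\kappa/p)$, and it vanishes unless $p/R_1$ or $p/R_2$ is $1+O(\kappa)$. Since $\sum_{j=1}^2[\bar cz]_j[u]_j=\Re(c\bar zu)$, the left side in the lemma equals $\int_{R_1}^{R_2}\Re(c\bar zu)\,dp/p$, up to the stated error.

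Now $|u|=1$, $pz'=u-z$ almost everywhere, and $2\gamma(1-\ii\omega)=c+1$. Hence
$$
\gamma(1-|w|^2)=\Re\big((c+1)\bar zu\big)-|z|^2=\Re(c\bar zu)+p\frac d{dp}\frac{|z|^2}2 .
$$
Integrating against $dp/p$ gives the result.
\end{proof}

\subsection{Lower bound}
We need a standard consequence of the second moment method (compare \cite{Haw,Lyo}).

\begin{lem}\label{perc}
Let $\varepsilon>0$. Consider a diagonal IFS whose contraction ratios are at most $\rho^{1/\varepsilon}$ and whose attractor satisfies $\dim_HK>\varepsilon$. Then $\dim_HK(\rho)\ge\dim_HK-\varepsilon$ almost surely on $\{K(\rho)\ne\emptyset\}$.
\end{lem}

\begin{proof}
Let $0<s<\dim_HK-\varepsilon$. By Frostman's lemma, there is a probability measure $m$ on $\Sigma$ such that $\pi m$ has finite $(s+\varepsilon)$-energy. Let $m_t$ be $\rho^{-t}$ times the restriction of $m$ to the surviving cylinders of generation $t$. This is a martingale of measures. If the longest common prefix of $\sigma$ and $\sigma'$ has length $k$, then $\rho^{-k}\le C|\pi\sigma-\pi\sigma'|^{-\varepsilon}$. So the masses of the $m_t$ are bounded in $L^2$, and the expected $s$-energies of the $\pi m_t$ are bounded. With positive probability the weak limit of $\pi m_t$ is thus a non-zero measure on $K(\rho)$ of finite $s$-energy.

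The probability that $\dim_HK(\rho)<s$ is a fixed point of the offspring generating function. It is less than $1$, so it equals the extinction probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(1)]
Choose $u_t\in\Theta$ in the same arc as $(Lt)^{\ii\omega}$ and within $\kappa$ of it. For large $R$ we have $z(R)=R^{\ii\omega}/(1+\ii\omega)+O(\kappa)$, and $u(p)=R^{\ii\omega}+O(\kappa)$ between $R$ and $p_j(R)$. Also $p_j(R)-R=\kappa R[\bar cz(R)]_j+O(\kappa^2R)$ for $j=1,2$. Therefore
$$
G(R)=\kappa R\Big(\Re\frac c{1-\ii\omega}+O(\kappa)\Big)=\kappa R\,(\gamma+O(\kappa)),
$$
and Lemma~\ref{count} gives $\dim_HF\ge\frac32+\gamma\kappa^2-O(\kappa^3)$.

Let $E'=\{\xi_\tau(\mathbf a):a_p\in\widehat\Sc(u(p))\text{ for all }p\}$. The sets $\widehat\Sc(u(p))$ and $\Sc(p)$ differ for only $O_L(\log R)$ integers $p\le R$. Hence $E_\tau(\Sc)\subset E'+E''$ for a set $E''$ of zero upper box dimension, and so $\dim_HE'=r$.

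Let $\widetilde K_\tau$ be the attractor of the system obtained by deleting the last coordinate. It contains $F\times E'$, so $\dim_H\widetilde K_\tau\ge r+\frac32+\gamma\kappa^2-O(\kappa^3)$. (See \cite[Chapter 8]{Mat} for the product inequalities used here.) All contraction ratios are at most $b^{-L/2}$, so Lemma~\ref{perc} applies with $\varepsilon=2\kappa^3$, by \eqref{L}. For small $\kappa$ we get
\begin{equation}\label{low}
\dim_HK_\tau(\rho)\ge\dim_H\widetilde K_\tau(\rho)\ge D'
\end{equation}
almost surely on non-extinction.
\end{proof}

\subsection{Measures of nearly full dimension}
\begin{proof}[Proof of Theorem~\ref{C}(2)]
Let $\sigma$ have law $m$, so that $u$, $z$, $w$ and $G$ are now random. Let $\xi$ be the $\R^r$-component of $\pi_\tau(\sigma)$. It is the image under $\xi_\tau$ of the concatenation of the digits of the letters of $\sigma$.

\emph{Step 1: entropy bounds.} The lower local dimension of $\pi_\tau m$, computed with grid cubes, is almost everywhere at least $\underline{\dim}_H\pi_\tau m$. By Fatou's lemma, $H_R(\pi_\tau\sigma)\ge DR$ for large $R$. Let $U_R$ be the list of the first $\lceil2R/L\rceil$ types. Both $H(U_R)$ and the entropy $H_R$ of the last coordinate are $O(\kappa^3R)$. Lemma~\ref{count} therefore gives
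$$
DR\le\tfrac32R+\kappa\,\E G(R)+H_R(\xi\mid U_R)+O(\kappa^3R).
$$
Since $H_R(\xi\mid U_R)\le rR+O_\tau(1)$ and $G(R)=O(\kappa R)$, for large $R$ we have
\begin{equation}\label{two}
\E G(R)\ge\kappa R\,(\gamma-O(\kappa^{1/2})),\qquad H_R(\xi\mid U_R)\ge(r-O(\kappa^2))R.
\end{equation}

\emph{Step 2: $w$ is small around every large position.} By \eqref{two} and Lemma~\ref{calib}, for large $R_1<R_2$,
\begin{equation}\label{defect}
\gamma\,\E\int_{R_1}^{R_2}|w|^2\frac{dp}p\le\frac{\E|z(R_1)|^2-\E|z(R_2)|^2}2+O\Big(\kappa^{1/2}\Big(1+\ln\frac{R_2}{R_1}\Big)\Big).
\end{equation}
Put $T=\kappa^{-1/4}$ and let $n=Lt$ be large. Apply \eqref{defect} to the intervals $[ne^{-2T},ne^{-T}]$ and $[ne^T,ne^{2T}]$, using only $|z|\le1$. We find a point $R_1$ in the first and a point $R_2$ in the second with $\E|w(R_k)|^2=O(\kappa^{1/4})$. As $|z|^2=\gamma|u-w|^2$, it follows that $\E|z(R_k)|^2=\gamma+O(\kappa^{1/8})$ for $k=1,2$. Applying \eqref{defect} again, between these two points, we obtain
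\begin{equation}\label{local}
\E\int_{ne^{-T}}^{ne^T}|w|^2\frac{dp}p=O(\kappa^{1/8}).
\end{equation}

\emph{Step 3: choice of the types.} Fix a small $\varepsilon>0$, and assume that $T\ge\ln(M/\varepsilon)$. Let $U$ be the list of the first $Mt$ types, and $\mathbf a'=(a'_p)$ the list of the first $Mn$ digits. Consider the following three functions of the value $\mathbf u$ of $U$:
\begin{gather*}
\int_{\varepsilon n}^{Mn}|w|^2\frac{dp}p,\qquad rMn+C_\tau-H_{Mn}(\xi_\tau(\mathbf a')\mid U=\mathbf u),\\
I\big((a'_p)_{p\le n};(a'_p)_{p>n}\mid U=\mathbf u\big).
\end{gather*}
They are non-negative for a suitable constant $C_\tau$. The first has mean $O(\kappa^{1/8})$, by \eqref{local}. The second has mean $O(\kappa^2n)$, by \eqref{two} and $|\xi-\xi_\tau(\mathbf a')|=O_\tau(b^{-Mn})$. The third has mean at most $I_m(t,M)+H(U)\le I_m(t,M)+M\kappa^3n$. By Markov's inequality, there is a value $\mathbf u$ at which each of the three is at most four times its mean. We condition on this value.

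\emph{Step 4: the types follow the schedule.} From $pz'=\ii\omega z+w$ we get
$$
p\frac d{dp}\big(p^{-\ii\omega}z\big)=p^{-\ii\omega}w .
$$
So $p^{-\ii\omega}z(p)$ varies by $O_\varepsilon(\kappa^{1/16})$ on $[\varepsilon n,Mn]$. Since $u=(1+\ii\omega)z+w$ and $|u|=1$, there is $\phi>0$ such that
$$
\int_{\varepsilon n}^{Mn}|u(p)-(p/\phi)^{\ii\omega}|^2\frac{dp}p=O_\varepsilon(\kappa^{1/8}).
$$
If $\widehat\Sc(u(p))\ne\Sc(p/\phi)$, then $p\le\varepsilon n$, or $|u(p)-(p/\phi)^{\ii\omega}|\ge\varepsilon$, or $(p/\phi)^{\ii\omega}$ is within $\varepsilon$ of an endpoint of one of the arcs. If $\kappa$ is small in terms of $\varepsilon$, this happens for $O(\varepsilon n)$ integers $p\le Mn$.

At these positions, replace $a'_p$ by a fixed element of $\Sc(p/\phi)$, and call the resulting sequence $\mathbf a$. Then \eqref{c1} holds. The replacement lowers $H_{Mn}$ by at most $O(\varepsilon n)$, and does not increase the mutual information. Choosing first $\varepsilon$ and then $\kappa$ small in terms of $\Sc$, $M$ and $\delta$ gives \eqref{c2} and \eqref{c3}.
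\end{proof}

\section{The irrationality exponent. Proof of Theorem~\ref{A}}\label{secA}

In this section $b=2$, and implied constants may depend on $\tau$ and on the schedule. Given $\Lambda>1$, define $s\in(1,\Lambda)$ by $s-1=(\mu_0-1)(\Lambda-s)$. Let $\Sc_0$ be the schedule with $r=1$ given by
$$
\Sc_0=\{0,1\}^2\ \text{ on }(1,s],\qquad\Sc_0=\{(0,0)\}\ \text{ on }(s,\Lambda].
$$
Each period thus consists of a \emph{free} stage followed by an \emph{empty} stage, the first being $\mu_0-1$ times as long as the second. We will use the product schedule
$$
\Sc(p)=\prod_{j=0}^{r-1}\Sc_0(\Lambda^{-j/r}p),
$$
with $\Lambda$, $r$ and an auxiliary number $\theta>1$ chosen as follows. If $\mu_0=2$, put $r=1$ and $\lambda=1$, and take $\Lambda$ close to $1$. If $\mu_0>2$, put $\lambda=s/(\Lambda-s)$, which tends to $\mu_0-1$ as $\Lambda\to\infty$, and take first $\Lambda$ and then $r$ large. In both cases we can arrange that
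\begin{equation}\label{choice}
\Delta:=\min\big(\theta-1,\ \mu_1-1-\lambda\theta\Lambda^{1/r}\big)>0.
\end{equation}
Put $B=\theta\Lambda^2/(\Lambda-s)$, and apply Theorem~\ref{C} with $M=1$ and $\delta=\Delta/(2B)$.

\subsection{Lower bound}
Part (1) of Theorem~\ref{A} follows from Theorem~\ref{C}(1), the product inequality for Hausdorff dimension, and the next lemma.

\begin{lem}
Let $\tau$ be irrational with $\mu(\tau)\le\mu_0$. Then $\dim_HE_\tau(\Sc_0(\cdot/\phi))=1$ for every $\phi>0$.
\end{lem}

\begin{proof}
Put $n_k=\lfloor\phi\Lambda^k\rfloor$ and $h_k=\lfloor\phi s\Lambda^k\rfloor-n_k$. Let $q_k$ be the largest denominator of a convergent of $\tau$ with $q_k\le2^{h_k}$. The next denominator is at most $q_k^{\mu_0-1+o(1)}$. Hence
\begin{equation}\label{qk}
h_k+\log q_k\ge n_{k+1}-n_k-o(n_k).
\end{equation}
By the best approximation property of convergents, the numbers $X+\tau Y$ with $X,Y\in\Z$ and $0\le Y<q_k$ are $(2q_k)^{-1}$-separated.

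Take independent random integers $X_k$ and $Y_k$, uniform in $[0,2^{h_k})$ and $[0,q_k)$ respectively, and put $\zeta_k=2^{-n_k-h_k}(X_k+\tau Y_k)$. Then $\zeta=\sum_{k\ge0}\zeta_k$ lies in the set under consideration. Let $n_k\le R\le n_{k+1}$. By the separation and \eqref{qk}, the probability that $\zeta_k$ belongs to a given interval of length $O(2^{-R})$ is
\begin{equation}\label{block}
O\Big(\frac{1+q_k2^{n_k+h_k-R}}{q_k2^{h_k}}\Big)\le2^{-(R-n_k)+o(n_k)} .
\end{equation}
Moreover $\sum_{l>k}\zeta_l=O(2^{-n_{k+1}})$. Suppose that $\zeta$ lies in a given interval of length $2^{-R}$, where $n_N\le R\le n_{N+1}$. Then, for each $k\le N$, the term $\zeta_k$ lies in an interval of length $O(2^{-\min(R,n_{k+1})})$ determined by the earlier terms. Multiplying the bounds \eqref{block} shows that this has probability at most $2^{-R+o(R)}$. The mass distribution principle concludes the proof.
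\end{proof}

\subsection{Upper bound}
We use an elementary count, of the kind familiar from projections of the one-dimensional Sierpinski gasket \cite{Ken}.

\begin{lem}\label{cover}
Suppose that $|\tau-a/q|\le q^{-\mu_1}$, and put $Q=\log q$. For $h,\ell\ge0$, the numbers $X+\tau Y$ with integers $0\le X,Y<2^h$ are covered by
$$
O\big(2^{\,h+\ell-\min(\ell-Q,\ (\mu_1-1)Q-h)}\big)
$$
intervals of length $2^{-\ell}$.
\end{lem}

\begin{proof}
Each of these numbers is within $2^hq^{-\mu_1}$ of one of $O(2^hq)$ multiples of $1/q$. So $O(2^hq(1+2^{h+\ell}q^{-\mu_1}))$ intervals suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(2)]
There are arbitrarily large $q$ with $|\tau-a/q|\le q^{-\mu_1}$ for some integer $a$; the fraction need not be reduced. Put $Q=\log q$, and let $n$ be the least multiple of $L$ with $n\ge BQ$. Suppose that $\dim_HK_\tau>D$. By Frostman's lemma and Theorem~\ref{C}(2), for large $q$ we obtain $\phi$ and $\mathbf a$ satisfying \eqref{c1} and \eqref{c2}.

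The lengths of the empty stages of $\Sc(\cdot/\phi)$, taken over all $r$ coordinates, form a geometric progression of ratio $\Lambda^{1/r}$. So some coordinate has a period $(P,\Lambda P]$ whose empty stage has length
$$
\ell=(\Lambda-s)P\in[\theta Q,\theta\Lambda^{1/r}Q].
$$
Note that $\Lambda P\le BQ\le n$. Let $\zeta$ be this coordinate of $\xi_\tau(\mathbf a)$. We claim that
\begin{equation}\label{claim}
H_{\Lambda P}(\zeta)\le\Lambda P-\Delta Q+O(\log n).
\end{equation}
The digits in $(sP,\Lambda P]$ vanish, and the later ones contribute $O(2^{-\Lambda P})$ to $\zeta$.

If $\mu_0>2$, the digits up to $sP$ contribute $2^{-h}(X+\tau Y)$, where $h=\lfloor sP\rfloor=\lambda\ell+O(1)$ and $0\le X,Y<2^h$. Lemma~\ref{cover} and \eqref{choice} give \eqref{claim}.

If $\mu_0=2$, there are $P/2+O(\log n)$ free positions up to $P$. So the digits up to $P$ have entropy at most $P+O(\log n)$. The free stage $(P,sP]$ contains $h=\ell+O(1)$ positions. By Lemma~\ref{cover} and \eqref{choice}, its contribution to $\zeta$ has entropy at most $2\ell-\Delta Q+O(1)$ at scale $2^{-\Lambda P}$. Since $\Lambda P=P+2\ell$, we again get \eqref{claim}.

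Refining the scale, and using the trivial bound for the other coordinates, we find that $H_n(\xi_\tau(\mathbf a))\le rn-\Delta Q+O(\log n)$. As $\delta n=\Delta Q/2+O(L)$, this contradicts \eqref{c2} for large $q$.
\end{proof}

\section{Long memory. Proof of Theorem~\ref{B}}\label{secB}

\subsection{The schedule}
Take $b=9$, $r=1$ and $\Lambda=16$. Put
\begin{gather*}
X_1=\{0,2,4,6,7\},\qquad Y_1=\{0,1\},\\
X_2=\{0,1,4,5,6\},\qquad Y_2=\{0,2\}.
\end{gather*}
Then
\begin{equation}\label{sums}
X_1+Y_1=X_2+Y_2=\{0,\dots,8\},\qquad\#(X_1+Y_2)=\#(X_2+Y_1)=7.
\end{equation}
Let
$$
P_1=(8,9],\quad P_2=(64,80],\quad Q_1=(104,105],\quad Q_2=(160,176],
$$
so that $Q_j=P_j+96$. The intervals $16^kP_j$ and $16^kQ_j$, for $k\in\Z$ and $j=1,2$, are pairwise disjoint. We call them the \emph{sending} and \emph{receiving} stages of kind $j$. Define
$$
\Sc(p)=\begin{cases}
\{0,\dots,8\}\times Y_j&\text{on sending stages of kind }j,\\
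X_j\times\{0\}&\text{on receiving stages of kind }j,\\
\{0,\dots,8\}\times\{0\}&\text{elsewhere.}
\end{cases}
$$
Let $\mathcal N=\{96\cdot16^k:k\ge0\}$ and $\tau=\sum_{N\in\mathcal N}9^{-N}$. With the convention that undefined digits are $0$,
\begin{equation}\label{S}
\xi_\tau(\mathbf a)=\sum_{p\ge1}S_p9^{-p},\qquad S_p=x_p+\sum_{N\in\mathcal N}y_{p-N}=O(\log(p+1)).
\end{equation}

\begin{lem}\label{single}
For $\phi>0$ and $j\in\{1,2\}$ there is $N\in\mathcal N$ with the following property. For every digit sequence obeying $\Sc(\cdot/\phi)$, and every integer $p\in\phi Q_j$, one has $S_p=x_p+y_{p-N}$. If $\phi=16^k$ with $k\ge0$, one can take $N=96\cdot16^k$.
\end{lem}

\begin{proof}
The last sending stage before $\phi Q_1$ ends at $80\phi$, and the last one before $\phi Q_2$ ends at $144\phi$. So $y_{p-N}\ne0$ with $p\in\phi Q_j$ forces $16\phi<N\le176\phi$. This interval contains at most one element of $\mathcal N$.
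\end{proof}

\subsection{Correlated digits give full dimension}
\begin{lem}\label{full}
One has $\dim_HE_\tau(\Sc)=1$.
\end{lem}

\begin{proof}
Let $(V_p)$ be independent and uniform in $\{0,\dots,8\}$. For $p\in16^kQ_j$ with $k\ge0$, use \eqref{sums} to write
$$
V_p=x_p+y_{p-96\cdot16^k},\qquad x_p\in X_j,\quad y_{p-96\cdot16^k}\in Y_j,
$$
according to a fixed rule. Put $x_p=V_p$ outside the receiving stages, and give the value $0$ to all remaining $x_p$ and $y_p$. This sequence obeys $\Sc$. By Lemma~\ref{single}, $S_p=V_p$ on the receiving stages with $k\ge0$.

Let $R$ be a large integer and $J$ an interval of length $9^{-R}$. Let $\mathcal Q$ be the set of positions $p\le R$ in these receiving stages. It is a union of $O(\log R)$ blocks $(p',p'']\cap\Z$ with integer endpoints. For such a block, \eqref{S} gives
$$
9^{p''}\xi_\tau(\mathbf a)\equiv\sum_{p'<p\le p''}V_p9^{p''-p}+O(\log R)\pmod{9^{p''-p'}}.
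$$
So the event $\xi_\tau(\mathbf a)\in J$ leaves $O(\log R)$ possibilities for the $V_p$ on each block. It therefore confines $(V_p)_{p\in\mathcal Q}$ to a set of probability at most $9^{-\#\mathcal Q+o(R)}$.

Now condition on the $V_p$ at all receiving positions. Then $\xi_\tau(\mathbf a)$ is a constant plus the sum of $V_p9^{-p}$ over the other positions. It belongs to $J$ with conditional probability $O(9^{-R+\#\mathcal Q})$. Altogether $\mathbb P(\xi_\tau(\mathbf a)\in J)\le9^{-R+o(R)}$, which proves the lemma.
\end{proof}

\subsection{Nearly independent digits lose entropy}
The conditioning argument in the next lemma is the wringing technique of Dueck and Ahlswede \cite{Due,Ahl}.

\begin{lem}\label{wring}
There is $\eta\in(0,1-\log7)$ with the following property. Let $j\in\{1,2\}$ and $\ell\in\N$. For random vectors $\mathbf x\in X_j^\ell$ and $\mathbf y\in Y_j^\ell$,
$$
H(\mathbf x+\mathbf y)\le(1-\eta)\ell+2\eta^{-2}I(\mathbf x;\mathbf y).
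$$
\end{lem}

\begin{proof}
First let $x\in X_j$ and $y\in Y_j$ be independent, and let $\zeta\ne1$ be a ninth root of unity. Then $\E\zeta^y\ne0$, since $Y_j$ has two elements and $-1$ is not a ninth root of unity. If $x+y$ were uniform in $\{0,\dots,8\}$, we would get $\E\zeta^x=0$ for all such $\zeta$. So $x$ would be uniform modulo $9$, which is impossible. Hence $H(x+y)<1$.

By compactness, for small $\eta$ every joint law with $I(x;y)\le2\eta^2$ satisfies $H(x+y)\le1-2\eta$. Since $H(x+y)\le1$ always, every joint law satisfies
\begin{equation}\label{letter}
H(x+y)\le1-2\eta+\eta^{-1}I(x;y).
\end{equation}

We now build a list $\mathcal C$ of random variables, initially empty. As long as some $p$ satisfies $I(x_p;y_p\mid\mathcal C)>\eta^2$, add $(x_p,y_p)$ to $\mathcal C$. The chain rule gives
$$
I(\mathbf x;\mathbf y\mid\mathcal C)\ge I(x_p;y_p\mid\mathcal C)+I(\mathbf x;\mathbf y\mid\mathcal C,x_p,y_p).
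$$
So the process stops after at most $\eta^{-2}I(\mathbf x;\mathbf y)$ steps, and then $H(\mathcal C)\le2\eta^{-2}I(\mathbf x;\mathbf y)$. Averaging \eqref{letter} over $\mathcal C$ gives $H(x_p+y_p\mid\mathcal C)\le1-\eta$ for every $p$. The lemma follows by subadditivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Apply Theorem~\ref{C} with $M=12$, and with $\delta$ so small that $(1+2\eta^{-2})\delta<\eta/288$. Part (1) follows from Lemma~\ref{full}.

Suppose that $\underline{\dim}_H\pi m>D$. For large $t$, take $n=Lt$, $\phi$ and $\mathbf a$ as in Theorem~\ref{C}(2). Multiplying $\phi$ by a power of $16$, we may assume that $9\le n/\phi<144$. Put $j=1$ if $n/\phi\le104$, and $j=2$ otherwise. Let $J=\phi Q_j\cap\Z$. Then $J\subset(n,12n]$ and $\#J\ge n/144-1$. Moreover, every sending stage of kind $j$ which precedes $J$ is contained in $(0,n]$.

Write $J=(p',p'']\cap\Z$ with $p',p''\in\Z$. In \eqref{S}, the sum over $p\le p'$ takes $O(9^{p'})$ values, and the sum over $p>p''$ is $O(9^{-p''}\log n)$. Hence
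\begin{equation}\label{split}
H_{12n}(\xi_\tau(\mathbf a))\le12n-\#J+H\big((S_p)_{p\in J}\big)+O(\log n).
\end{equation}
By Lemma~\ref{single}, $S_p=x_p+y_{p-N}$ on $J$. Let $J'$ be the set of those $p\in J$ for which $p-N$ is in a sending stage of kind $j$. For $p\in J\setminus J'$ we have $H(S_p)\le\log7\le1-\eta$, by \eqref{sums}. For $p\in J'$ we have $p-N\le n<p$. Lemma~\ref{wring} and \eqref{c3} therefore give
$$
H\big((S_p)_{p\in J}\big)\le(1-\eta)\#J+2\eta^{-2}\big(4I_m(t,12)+\delta n\big).
$$
Combining this with \eqref{c2} and \eqref{split}, we obtain
\begin{equation}\label{memory}
8\eta^{-2}I_m(t,12)\ge\frac{\eta Lt}{288}-O(\log(Lt))\qquad\text{for all large }t.
\end{equation}
In particular, $m$ does not have short memory.

Now let $m$ have short memory. If $\pi m$ were not carried by a set of dimension at most $D$, there would be a Borel set $E\subset\Sigma$ with $m(E)>0$ such that $m_E=m(\cdot\mid E)$ satisfies $\underline{\dim}_H\pi m_E>D$. Conditioning on $\mathbf 1_E$ increases mutual information by at most $\log2$, so
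$$
m(E)\,I_{m_E}(t,12)\le I_m(t,12)+\log2 .
$$
This contradicts \eqref{memory} for $m_E$, and proves (2).

Finally, by Fatou's lemma, the expectation of an inhomogeneous Mandelbrot measure is dominated by the product measure $m=\bigotimes_k\nu_k$. By (2), there is a Borel set $E'$ with $\dim_HE'\le D$ and $m(\pi^{-1}E')=1$. The random measure almost surely gives no mass to the complement of $\pi^{-1}E'$. This proves (3).
\end{proof}

\section{The case $d=4$, and remaining questions}\label{last}

The last coordinate served only to obtain strong separation. The lower bound \eqref{low} was proved for the system without it, and all the upper bounds pass to Lipschitz images. Thus Theorem~\ref{A} with $\mu_0=2$, Corollary~\ref{corA} and Theorem~\ref{B} hold in $\R^4$ once strong separation is dropped. These four-dimensional systems have no exact overlaps when $\tau$ is irrational. Indeed, the first three coordinates of a composition determine the types and the integers $k_j$, and the fourth determines the digits. They are exponentially separated when $\mu(\tau)<\infty$.

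We have not settled the cases $d\le3$. The method needs three coordinates to impose the schedule and one more to follow it. Nor have we decided whether the variational principle of \cite{BB}, extended to blocks of letters, holds for all self-affine sets with algebraic coefficients. The parameter in Theorem~\ref{B} is transcendental.

\appendix
\section{Main notation}

\begin{center}
\footnotesize
\begin{tabular}{p{1.2in}p{3.4in}}
\hline
$K$, $K(\rho)$ & a sponge, and its percolation with retention probability $\rho$\\
$\mu(\tau)$ & irrationality exponent of $\tau$\\
$I_m(t,M)$ & mutual information between $\sigma_1\cdots\sigma_t$ and $\sigma_{t+1}\cdots\sigma_{Mt}$\\
$H_R$ & entropy at scale $b^{-R}$\\
$\Sc$, $\Lambda$, $\phi$ & a schedule, its multiplicative period, and a phase\\
$\xi_\tau$, $E_\tau(\Sc)$ & value of a digit sequence, and Moran set of $\Sc$\\
$\Theta$, $L$, $\kappa$ & set of types, number of digits in a letter, small parameter\\
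$u$, $z$, $w$ & current type, its running average, and $u-(1+\ii\omega)z$\\
$G$ & deviation in the covering exponent of $F$ (Lemma~\ref{count})\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\bibitem{Ahl} R. Ahlswede, An elementary proof of the strong converse theorem for the multiple-access channel, \emph{J. Combin. Inform. System Sci.} 7 (1982).
\bibitem{Bak} S. Baker, Iterated function systems with super-exponentially close cylinders, \emph{Adv. Math.} 379 (2021).
\bibitem{Bar} K. Bara\'nski, Hausdorff dimension of the limit sets of some planar geometric constructions, \emph{Adv. Math.} 210 (2007).
\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, Hausdorff dimension of planar self-affine sets and measures, \emph{Invent. Math.} 216 (2019).
\bibitem{BK} B. B\'ar\'any and A. K\"aenm\"aki, Super-exponential condensation without exact overlaps, \emph{Adv. Math.} 379 (2021).
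\bibitem{BB} J. Barral and G. Brunet, Variational principles for Hausdorff and packing dimensions of fractal percolation on self-affine sponges, arXiv:2505.11721.
\bibitem{BF} J. Barral and D.-J. Feng, Dimensions of random statistically self-affine Sierpinski sponges in $\R^k$, arXiv:2002.00642.
\bibitem{Bed} T. Bedford, \emph{Crinkly curves, Markov partitions and dimension}, Ph.D. thesis, University of Warwick, 1984.
\bibitem{Bug} Y. Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge University Press, 2004.
\bibitem{DS} T. Das and D. Simmons, The Hausdorff and dynamical dimensions of self-affine sponges: a dimension gap result, \emph{Invent. Math.} 210 (2017).
\bibitem{Due} G. Dueck, The strong converse to the coding theorem for the multiple-access channel, \emph{J. Combin. Inform. System Sci.} 6 (1981).
\bibitem{Fen} D.-J. Feng, Dimension of invariant measures for affine iterated function systems, \emph{Duke Math. J.} 172 (2023).
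\bibitem{FH} D.-J. Feng and H. Hu, Dimension theory of iterated function systems, \emph{Comm. Pure Appl. Math.} 62 (2009).
\bibitem{FS} J. M. Fraser and P. Shmerkin, On the dimensions of a family of overlapping self-affine carpets, \emph{Ergodic Theory Dynam. Systems} 36 (2016).
\bibitem{GL} D. Gatzouras and S. P. Lalley, Statistically self-affine sets: Hausdorff and box dimensions, \emph{J. Theoret. Probab.} 7 (1994).
\bibitem{Haw} J. Hawkes, Trees generated by a simple branching process, \emph{J. London Math. Soc.} 24 (1981).
\bibitem{Hoc} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014).
\bibitem{HR} M. Hochman and A. Rapaport, Hausdorff dimension of planar self-affine sets and measures with overlaps, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{Jur} N. Jurga, Nonexistence of the box dimension for dynamically invariant sets, \emph{Anal. PDE} 16 (2023).
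\bibitem{Ken} R. Kenyon, Projecting the one-dimensional Sierpinski gasket, \emph{Israel J. Math.} 97 (1997).
\bibitem{KP} R. Kenyon and Y. Peres, Measures of full dimension on affine-invariant sets, \emph{Ergodic Theory Dynam. Systems} 16 (1996).
\bibitem{KK} S. Kittle and C. Kogler, The exact overlaps conjecture for self-similar measures on the real line, arXiv:2610.10511.
\bibitem{LG} S. P. Lalley and D. Gatzouras, Hausdorff and box dimensions of certain self-affine fractals, \emph{Indiana Univ. Math. J.} 41 (1992).
\bibitem{LPZ} J. Li, W. Pan and Z. Zhang, Dimension of affine iterated function systems on $\R^d$, arXiv:2610.15485.
\bibitem{Lyo} R. Lyons, Random walks and percolation on trees, \emph{Ann. Probab.} 18 (1990).
\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem{McM} C. McMullen, The Hausdorff dimension of general Sierpi\'nski carpets, \emph{Nagoya Math. J.} 96 (1984).
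\bibitem{OAI} OpenAI, The entropy-rate dimension formula for self-similar measures on the line, preprint, 2026, \url{github.com/openai/math}.
\bibitem{PS} L. Pardo-Sim\'on, Dimensions of an overlapping generalization of Bara\'nski carpets, \emph{Ergodic Theory Dynam. Systems} 39 (2019).
\bibitem{Rap} A. Rapaport, The exact overlaps conjecture for diagonal self-affine sets, arXiv:2612.02048.
\bibitem{Wu} M. Wu, Projection theorems with countably many exceptions and applications to the exact overlaps conjecture, arXiv:2503.21923.
\bibitem{Box} \emph{Self-affine sets with distinct lower and upper box dimensions}, arXiv:2612.11237.
\end{thebibliography}

\end{document}
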